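\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rn}{\R^N}
\newcommand{\intrn}{\int_{\R^N}}
\newcommand{\diff}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nld}[1]{\|#1\|_{L^2}}
\let\le=\leqslant
\let\ge=\geqslant
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[No mass at the self-similar scale]
{No mass at the self-similar scale for radial blow-up solutions of the $L^2$ critical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider radial $H^1$ solutions, of arbitrary mass, of
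\[
i\partial_t u+\Delta u+|u|^{4/N}u=0,\qquad N\ge2,
\]
which blow up at a finite time $T$. We prove that the whole collapsing mass lies in a ball of radius $o(\sqrt{T-t})$. We deduce that regularity of the residual profile forces fast blow-up, and that a solution with no residual profile has variance exactly $8E(T-t)^2$. In particular, radial zero energy solutions with finite, non-constant variance blow up in both time directions.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the scale at which mass collapses for the $L^2$ critical nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
i\partial_t u+\Delta u+|u|^{4/N}u=0,\quad u(0,\cdot)=u_0\in H^1(\rn),
\end{equation}
in dimension $N\ge2$, for radial data of any size.

We refer to~\cite{caz} for the following standard facts. Problem~\eqref{nls} has a unique maximal solution $u\in C([0,T),H^1)$, and $\nld{\nabla u(t)}\to\infty$ as $t\uparrow T$ if $T<\infty$. The \emph{mass} and the \emph{energy},
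\[
M=\intrn|u|^2\diff x,\qquad
E=\frac12\intrn|\nabla u|^2\diff x-\frac{N}{2N+4}\intrn|u|^{2+4/N}\diff x,
\]
are conserved. The flow preserves $\Sigma=\{u\in H^1\mid xu\in L^2\}$, and in this space the \emph{variance} satisfies
\begin{equation}\label{glassey}
\Gamma(t):=\intrn|x|^2|u(t,x)|^2\diff x=\Gamma(0)+\Gamma'(0)t+8Et^2.
\end{equation}
Hence $T$ is at most the first positive zero of this polynomial, if there is one~\cite{gl}. Moreover, if $v$ solves the equation in $\Sigma$ on $[1/T,\infty)$, then its pseudo-conformal transform
\begin{equation}\label{pc}
u(t,x)=\frac{e^{-i\frac{|x|^2}{4(T-t)}}}{(T-t)^{N/2}}\,v\Big(\frac1{T-t},\frac{x}{T-t}\Big)
\end{equation}
solves it in $\Sigma$ on $[0,T)$, and conversely. Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^{1+4/N}=0$. Applied to $e^{it}Q$, formula~\eqref{pc} gives a solution $S$ which blows up at the rate $(T-t)^{-1}$. Merle~\cite{m93} proved that, up to symmetries, $S$ is the only solution of mass $\nld{Q}^2$ which blows up in finite time.

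For larger mass, a radial blow-up solution splits into two parts. There is a \emph{residual profile} $u^*\in L^2$ such that $u(t)\to u^*$ in $L^2(|x|>R)$ for every $R>0$ (see Lemma~\ref{limit.lem}). The remaining mass
\[
m_0=M-\nld{u^*}^2
\]
collapses to the origin. Merle and Tsutsumi~\cite{mt} showed that radial blow-up solutions satisfy $\liminf_{t\uparrow T}\|u(t)\|_{L^2(|x|<R)}\ge\nld{Q}$ for all $R>0$, so that $m_0\ge\nld{Q}^2$. Lower bounds on the blow-up rate locate a core of mass $\nld{Q}^2$, but they say nothing about the rest of $m_0$. In particular, they leave open whether part of it can collapse at the self-similar scale $\sqrt{T-t}$, around a much smaller core. Our main result excludes this.

\begin{theorem}\label{main.thm}
Let $N\ge2$, and let $u$ be a radial solution of~\eqref{nls} which blows up at time $T<\infty$. Then, for every $\eps>0$,
\[
\lim_{t\uparrow T}\int_{|x|>\eps\sqrt{T-t}}|u(t)-u^*|^2\diff x=0
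\quad\text{and}\quad
\lim_{t\uparrow T}\int_{|x|<\eps\sqrt{T-t}}|u(t)|^2\diff x=m_0.
\]
\end{theorem}

If the residual profile is slightly better than $L^2$ at the origin, we gain a power of $T-t$.

\begin{theorem}\label{rate.thm}
Let $u$ be as in Theorem~\ref{main.thm}, and suppose that $|x|^{-\sigma}u^*\in L^2$ for some $\sigma\in(0,1]$. Then there exist $c,C>0$ such that, for $t$ close to $T$,
\[
\int_{|x|<\sqrt{T-t}}|x|^2|u(t)|^2\diff x\le C(T-t)^{1+\sigma}
\quad\text{and}\quad
\nld{\nabla u(t)}\ge\frac{c}{(T-t)^{(1+\sigma)/2}}.
\]
\end{theorem}

By the inequalities of Hardy and H\"older, the hypothesis holds if $u^*\in H^\sigma$ and $\sigma<N/2$, or if $u^*\in L^p$ and $\sigma<N/2-N/p$. Thus, for $N\ge3$, a residual profile in $H^1$ forces at least the rate $(T-t)^{-1}$, and $S$ shows that this is optimal. Conversely, if $\nld{\nabla u(t)}=O((T-t)^{-1/2-\eta})$ for all $\eta>0$, then $u^*$ belongs to no $L^p$ with $p>2$.

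The case $u^*=0$, in which the entire mass collapses, is rigid.

\begin{theorem}\label{total.thm}
Let $u$ be as in Theorem~\ref{main.thm}. The following are equivalent:
\begin{enumerate}[label=\emph{(\roman*)}]
\item $u^*=0$;
\item $u_0\in\Sigma$, $E>0$ and $\Gamma(t)=8E(T-t)^2$ on $[0,T)$;
\item $u$ is the transform~\eqref{pc} of a solution $v\in C([1/T,\infty),\Sigma)$ with zero energy and constant variance.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{main.cor}
Let $N\ge2$ and let $u_0\in\Sigma\setminus\{0\}$ be radial.
\begin{enumerate}[label=\emph{(\alph*)}]
\item If the polynomial~\eqref{glassey} has a first positive zero $T_0$, and this zero is simple (for instance if $E<0$), then $T<T_0$.
\item If $E=0$ and $\Gamma'(0)\ne0$, then $u$ blows up in finite time in both time directions.
\item If $T=\infty$, there is $u_+\in L^2$ such that $\|u(t)-e^{it\Delta}u_+\|_{L^2(|x|>\eps\sqrt t)}\to0$ as $t\to\infty$, for every $\eps>0$.
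\end{enumerate}
\end{corollary}

In (b), identity~\eqref{glassey} alone gives blow-up only in the direction in which the variance decreases.

Results of this kind were known for mass slightly above $\nld{Q}^2$, through the work of Merle and Rapha\"el~\cite{mr04,mr05,mr06}. Their theory requires no symmetry, but relies on a spectral property which has been verified in low dimensions. They proved that $m_0=\nld{Q}^2$, and that either the rate is log-log and $u^*\notin L^p$ for $p>2$, or the rate is at least $(T-t)^{-1}$ and $u^*\in H^1$. They also proved that total collapse characterizes $S$, and that zero energy solutions other than solitary waves blow up in both directions. Total collapse at arbitrary mass was studied by Nawa and Tsutsumi~\cite{nt} for data in $\Sigma$. Theorem~\ref{total.thm} shows that, for radial solutions, finite variance is automatic and the variance cannot vanish to first order.

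There has recently been much progress at arbitrary mass. Finite time blow-up for negative energy is treated in~\cite{neg}, and the splitting of the mass at time $T$ into point masses and a residual profile in~\cite{dec}. The closest result to Theorem~\ref{main.thm} is due to Kwak and Kwon~\cite{kk}, who excluded blow-up at the self-similar \emph{rate} for all $L^2$ solutions. That statement concerns the smallest scale of the solution, whereas Theorem~\ref{main.thm} concerns the largest scale of its collapsing part. For radial $H^1$ solutions, Theorem~\ref{main.thm} implies $\sqrt{T-t}\,\nld{\nabla u(t)}\to\infty$, by~\eqref{ball} below. It is the counterpart of the absence of energy in the self-similar region for equivariant wave maps~\cite{stz}.

We do not treat non-radial solutions or the case $N=1$, since we use in an essential way that nothing concentrates away from the origin. Nor do we determine the possible values of $m_0$.

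The main tool is a virial identity for the \emph{logarithm} of the cumulative mass, which serves as a unique continuation principle. A multiplier linear in the cumulative mass gives the one-dimensional interaction Morawetz identity~\cite{cgt,pv}, and nonlinear functions of the cumulative mass were used for the generalized KdV equation in~\cite{zll}. Logarithmic convexity of a different kind, for weighted $L^2$ norms, underlies the uniqueness theorems of~\cite{ekpv}.

In Section~\ref{virial.sec} we bound the kinetic energy outside parabolas, and in Section~\ref{profile.sec} we compare the solution there with its residual profile. Section~\ref{log.sec} contains the logarithmic identity. Theorems~\ref{main.thm} and~\ref{rate.thm} are proved in Sections~\ref{proof1.sec} and~\ref{proof2.sec}, and the remaining statements in Section~\ref{proof3.sec}.

\begin{notation}
In Sections~\ref{virial.sec}--\ref{proof2.sec} we rescale so that $T=1$, and replace $u(t)$ by $\bar u(1-t)$. Thus $u\in C((0,1],H^1)$ is a radial solution which is \emph{singular at $t=0$}. We write $r=|x|$ and
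\[
\rho(t,r)=|\mathbb S^{N-1}|\,r^{N-1}|u(t,r)|^2,\quad
e_R(t)=\int_{|x|>R}|\nabla u(t)|^2,\quad
h_R(t)=\int_{|x|>R}\frac{|u(t)|^2}{|x|^2}.
\]
The mass at the self-similar scale is measured by
\[
b(t)=\intrn\min\Big\{\frac{|x|^2}{t},\frac{t}{|x|^2}\Big\}|u(t)|^2\diff x\le M,
\qquad B(t)=t+\sup_{0<s\le3t}b(s).
\]
We always take $t\le1/3$. Constants $C$ may depend on $N$ and $u$, and further dependence is indicated.
\end{notation}

\section{Localized virial identities}\label{virial.sec}

Since $N\ge2$, Young's inequality gives
\begin{equation}\label{young}
|u|^{4/N}=C(r^{-2})^{1-2/N}(\rho/r)^{2/N}\le C\big(r^{-2}+\rho/r\big).
\end{equation}
By integrating $\rho_r$ and using the Cauchy--Schwarz inequality, we also have
\begin{equation}\label{sup}
\sup_{r\ge R}\rho\le C\big(R^{-1}+e_R^{1/2}\big).
\end{equation}
More generally, let $a=a(r)\ge0$ be Lipschitz, with $a=0$ on $[0,R]$ and $a+r|a'|\le C$. Then
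\[
\|a\rho\|_{L^\infty}\le\int|(a\rho)_r|\diff r\le C\big(h_R^{1/2}+\nld{a\nabla u}\big),
\qquad \int\frac{a\rho}{r}\diff r\le Ch_R^{1/2}.
\]
Together with~\eqref{young}, this yields
\begin{equation}\label{gn}
\intrn a^2|u|^{2+4/N}\le C\big(h_R+h_R^{1/2}\nld{a\nabla u}\big).
\end{equation}

Recall that, for radial and compactly supported $\phi\in W^{4,\infty}(\rn)$, the function $V(t)=\int\phi|u(t)|^2$ is of class $C^2$, with $V'=2\im\int\bar u\,\nabla\phi\cdot\nabla u$ and
\begin{equation}\label{virial}
V''=4\int\phi''(r)|\nabla u|^2-\int\Delta^2\phi\,|u|^2-\frac4{N+2}\int\Delta\phi\,|u|^{2+4/N}.
\end{equation}
We use a weight of the type introduced by Ogawa and Tsutsumi~\cite{ot}. Fix $\Phi\ge0$, smooth on $(1,\infty)$, such that
\[
\Phi(z)=z^2-(z-1)_+^4\ \text{ on }[0,2],\qquad \Phi''\le1\ \text{ on }[2,\infty),\qquad \Phi=0\ \text{ on }[10,\infty).
\]
Set $\phi_R(x)=R^2\Phi(|x|/R)$, which is at most $|x|^2$, and
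\[
V_R(t)=\intrn\phi_R|u(t)|^2\diff x,\qquad D(R,t)=\int_0^ts\,e_R(s)\diff s.
\]
Note that, for every $R>0$,
\begin{equation}\label{bV}
b(t)\le V_R(t)/t+t\,h_R(t).
\end{equation}

\begin{lemma}\label{virial.lem}
For all $R>0$ we have
\begin{equation}\label{concave}
V_R''\le16E-e_{2R}+Ch_R
\end{equation}
and
\begin{equation}\label{mono}
\frac{\partial}{\partial t}\,\frac{V_R(t)}t\le-\frac{D(2R,t)}{t^2}+C\Big(1+\sup_{0<s\le t}h_R(s)\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $a=(2-\phi_R'')^{1/2}$. This function vanishes on $[0,R]$, equals $\sqrt{12}\,(r/R-1)$ on $[R,2R]$, is at least $1$ on $[2R,\infty)$ and is constant on $[10R,\infty)$. Hence~\eqref{gn} applies to it. By~\eqref{virial},
\[
V_R''=16E-4\nld{a\nabla u}^2-\int\Delta^2\phi_R|u|^2+\frac4{N+2}\int(2N-\Delta\phi_R)|u|^{2+4/N}.
\]
We have $|\Delta^2\phi_R|\le Cr^{-2}\mathbf 1_{r>R}$. Moreover $2-\Phi'(z)/z=4(z-1)^3/z$ on $[1,2]$, so that
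\[
2N-\Delta\phi_R=a^2+(N-1)(2-\phi_R'/r)\le Ca^2.
\]
Now~\eqref{gn} and Young's inequality give~\eqref{concave}.

Since $V_R$ is bounded, there are $s_n\downarrow0$ with $s_nV_R'(s_n)\to0$. We integrate $(sV_R'-V_R)'=sV_R''$ over $[s_n,t]$, use $V_R(s_n)\ge0$ and~\eqref{concave}, and let $n\to\infty$. Dividing by $t^2$ gives~\eqref{mono}.
\end{proof}

\begin{lemma}\label{energy.lem}
For every $\eps\in(0,1]$,
\[
\int_t^{2t}e_{\eps\sqrt s}(s)\diff s\le C_\eps\Big(t+\sup_{[t/2,3t]}b\Big).
\]
\end{lemma}

\begin{proof}
Let $R=\eps\sqrt t/2$. For $s\in[t/2,3t]$, a comparison of the weights shows that $V_R(s)\le Ct\,b(s)$ and $h_R(s)\le C_\eps b(s)/t$. Take $0\le\zeta\in C_0^\infty(1/2,3)$ with $\zeta=1$ on $[1,2]$. It suffices to multiply~\eqref{concave} by $\zeta(s/t)$ and to integrate by parts twice in $s$.
\end{proof}

Summing over the intervals $[2^{-k}t,2^{1-k}t]$, $k\ge1$, we obtain
\begin{equation}\label{I}
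I(t):=\int_0^te_{\sqrt s}(s)^{1/2}\diff s\le C\sqrt{tB(t)},
\qquad D(R,t)\le CtB(t)\ \text{ for }R\ge\sqrt t.
\end{equation}

\section{The residual profile}\label{profile.sec}

The existence of the residual profile is not new, see~\cite{mr05,dec}. We include a short proof for the radial case. Estimate~\eqref{lip} below comes from a differential inequality for a truncated variance, integrated from the blow-up time. This technique is used at minimal mass in~\cite{hk} and~\cite[Section~6]{cg}, where the flux is bounded by Banica's inequality~\cite{b}. Here the flux is bounded by~\eqref{I}.

\begin{lemma}\label{limit.lem}
There is $u^*\in L^2$ such that $u(t)\to u^*$ in $L^2(|x|>R)$ as $t\downarrow0$, for every $R>0$. If $\chi$ is real, bounded and Lipschitz, and vanishes for $|x|\le\sqrt t$, then
\begin{equation}\label{lip}
\nld{\chi u(s)}\le\nld{\chi u^*}+2\|\nabla\chi\|_{L^\infty}I(t),\qquad 0<s\le t.
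\end{equation}
\end{lemma}

\begin{proof}
Fix $R>0$. The function $f=1+e_R^{1/2}$ belongs to $L^1(0,1)$ by~\eqref{I}. By~\eqref{young} and~\eqref{sup}, $|u|^{4/N}\le C_Rf$ for $|x|>R$. Let $\chi_R$ be a smooth cut-off, equal to $0$ for $|x|\le R$ and to $1$ for $|x|\ge2R$, and let $z(t)=u(t+\tau)-u(t)$. The equation gives
\[
\Big|\frac{\mathrm d}{\mathrm dt}\nld{\chi_Rz(t)}^2\Big|\le C_R\big(f(t)+f(t+\tau)\big),
\]
whence
\[
\sup_{0<t\le s}\nld{\chi_Rz(t)}^2\le\nld{u(s+\tau)-u(s)}^2+2C_R\int_0^{s+\tau}f.
\]
Choosing first $s$ and then $\tau$ small, we see that $\chi_Ru(t)$ is Cauchy in $L^2$ as $t\downarrow0$. This defines $u^*$, and $\nld{u^*}^2\le M$.

For $\chi$ as in the statement and $s\le t$, we have
\[
\Big|\frac{\mathrm d}{\mathrm ds}\nld{\chi u(s)}^2\Big|\le4\|\nabla\chi\|_{L^\infty}\nld{\chi u(s)}\,e_{\sqrt s}(s)^{1/2}.
\]
Integrating from $s=0$ gives~\eqref{lip}.
\end{proof}

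We now define
\[
m(t,r)=m_0-\int_{|x|<r}|u(t)|^2\diff x,\qquad q(t)=\int_{|x|>\sqrt t}\frac{t}{|x|^2}|u^*|^2\diff x.
\]
By dominated convergence, $q(t)\to0$ as $t\downarrow0$.

\begin{lemma}\label{ext.lem}
The following estimates hold:
\begin{align}
\sup_{0<s\le t}h_R(s)&\le C\Big(\frac{q(t)}t+\frac{tB(t)}{R^4}\Big),&&R\ge2\sqrt t,\label{h}\\
V_R(t)&\le C\Big(tb(t)+I(t)^2+\int_{|x|<20R}|x|^2|u^*|^2\Big),&&R\ge\sqrt t,\label{V}\\
\int_{R<|x|<R'}|u(t)|^2&\le2\int_{|x|<2R'}|u^*|^2+\frac{Ct}{R^2},&&R'\ge R\ge2\sqrt t.\label{ann}
\end{align}
Moreover, for all $K\ge2$,
\begin{equation}\label{mK}
\limsup_{t\downarrow0}\ \sup_{K\sqrt t\le r\le2K\sqrt t}|m(t,r)|\le CK^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
We apply~\eqref{lip} and~\eqref{I} with three choices of $\chi$. For~\eqref{h}, take $\chi=\min\{r^{-1},R^{-2}(2r-R)_+\}$, whose Lipschitz constant is $2R^{-2}$.

For~\eqref{V}, the region $r\le2\sqrt t$ contributes at most $Ctb(t)$. Outside it we have $\phi_R\le4\chi^2$, where $\chi=(\min\{r-\sqrt t,20R-r\})_+$.

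For~\eqref{ann}, take $\chi$ piecewise linear, equal to $1$ on $[R,R']$ and to $0$ outside $[R/2,2R']$.

Finally, for fixed $R'$, Lemma~\ref{limit.lem} and the conservation of mass show that $m(t,R')\to-\int_{|x|<R'}|u^*|^2$. By~\eqref{ann}, the left-hand side of~\eqref{mK} is therefore at most $CK^{-2}+3\int_{|x|<2R'}|u^*|^2$. We conclude by letting $R'\downarrow0$.
\end{proof}

\section{A logarithmic virial identity}\label{log.sec}

The function $w=|\mathbb S^{N-1}|^{1/2}r^{(N-1)/2}u$ satisfies $|w|^2=\rho$ and
\[
iw_t+w_{rr}=Uw,\qquad U=\frac{(N-1)(N-3)}{4r^2}-|u|^{4/N}.
\]
With $j=2\im(\bar ww_r)$, the local laws for mass and momentum read
\begin{equation}\label{laws}
m_r=-\rho,\qquad m_t=j,\qquad j_t+\big(4|w_r|^2-\rho_{rr}\big)_r=-2\rho U_r.
\end{equation}
Here $\rho U_r$ stands for the distribution $(\rho U)_r-\rho_rU$. In this section, spatial integrals are taken with respect to $\mathrm dr$.

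\begin{lemma}\label{log.lem}
Let $J\subset(0,1]$ be a compact interval, and let $\chi$ be smooth with compact support in $J\times(0,\infty)$. Let $\delta>0$ be such that $m+\delta>0$ on $\supp\chi$. Set $g=(m+\delta)^{-1}$ and $\kappa=g\rho$. Then, on $J$,
\begin{equation}\label{log1}
\frac{\mathrm d}{\mathrm dt}\int\chi\log\Big(1+\frac m\delta\Big)=\int\chi gj+\int\chi_t\log\Big(1+\frac m\delta\Big)
\end{equation}
and
\begin{equation}\label{log2}
\frac{\mathrm d}{\mathrm dt}\int\chi gj=2\int\chi\big(\kappa_r^2+U\kappa_r\big)+\mathcal R,
\end{equation}
where
\[
\mathcal R=\int\chi_tgj+\int\chi_r\Big(4g|w_r|^2-\frac43\kappa^3+2\kappa U\Big)-\int\big(2\chi_{rr}\kappa^2+\chi_{rrr}\kappa\big).
\]
\end{lemma}

\begin{proof}
With the constant $m_0$ held fixed, all the terms are continuous with respect to $u\in H^1$. By continuous dependence and persistence of $H^2$ regularity~\cite[Sections~4.4 and~5.3]{caz}, we may assume that $u\in C(J,H^2)\cap C^1(J,L^2)$. Then $\chi g$ is of class $C^1$ and can be used as a test function in~\eqref{laws}.

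Identity~\eqref{log1} follows from $m_t=j$. Next, we have $g_t=-g^2j$, $g_r=g^2\rho$ and $4\rho|w_r|^2-j^2=\rho_r^2$. Therefore
\[
\frac{\mathrm d}{\mathrm dt}\int\chi gj
=\int\chi_tgj+\int\chi g^2(\rho_r^2-\rho\rho_{rr})+\int\chi_rg\big(4|w_r|^2-\rho_{rr}\big)+2\int(\chi\kappa)_rU.
\]
Differentiating $\kappa=g\rho$, we find
\[
g\rho_r=\kappa_r-\kappa^2,\qquad g\rho_{rr}=\kappa_{rr}-3\kappa\kappa_r+\kappa^3.
\]
Hence $g^2(\rho_r^2-\rho\rho_{rr})=\kappa_r^2+\kappa^2\kappa_r-\kappa\kappa_{rr}$, because the terms $\kappa^4$ cancel. Integration by parts now gives
\begin{align*}
\int\chi g^2(\rho_r^2-\rho\rho_{rr})&=2\int\chi\kappa_r^2-\frac13\int\chi_r\kappa^3-\frac12\int\chi_{rr}\kappa^2,\\
-\int\chi_rg\rho_{rr}&=-\int\chi_r\kappa^3-\frac32\int\chi_{rr}\kappa^2-\int\chi_{rrr}\kappa,
\end{align*}
and~\eqref{log2} follows.
\end{proof}

The point of~\eqref{log2} is that the lower bound $2(\kappa_r^2+U\kappa_r)\ge-U^2/2$ does not involve $\delta$. On the other hand, mass at the self-similar scale makes the integral in~\eqref{log1} of order $\sqrt t\,\log(1/\delta)$. These two facts are incompatible over long ranges of scales.

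\begin{proposition}\label{window.prop}
For every $\eta>0$ there is $\Lambda>1$ such that, for all sufficiently small $t$, the interval $[t/\Lambda,t]$ contains a time $s$ with $b(s)\le\eta$.
\end{proposition}

\begin{proof}
Fix $\eps\in(0,1]$ with $4\eps^2M\le\eta/4$. Let $\delta>0$ be small, to be chosen in terms of $\eta$. In this proof $C$ may depend on $\eta$, but \emph{not on $\delta$}. Suppose that $b>\eta$ on $J=[t_1,t_2]$, where $t_2\ge8t_1$ and $t_2$ is small, depending on $\delta$. We have to bound $t_2/t_1$.

\medskip
\noindent{\em Step 1: The functionals.}
By~\eqref{mK} with $K=1/\delta$, for $t\in J$,
\begin{equation}\label{mout}
|m(t,r)|\le C\delta^2\le\delta/2\quad\text{for }\sqrt t/\delta\le r\le2\sqrt t/\delta.
\end{equation}
As $m$ is non-increasing in $r$, it follows that $m\ge-C\delta^2$ for all $r\le2\sqrt t/\delta$. Furthermore,
\[
\eta<b(t)\le4\eps^2M+m(t,2\eps\sqrt t)-m(t,\sqrt t/\delta)+M\delta^2.
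\]
For small $\delta$ this implies
\begin{equation}\label{min}
m(t,r)\ge\eta/2\quad\text{for }r\le2\eps\sqrt t.
\end{equation}

Let $\chi(t,r)=\chi_0(r/\sqrt t)$, where $0\le\chi_0\le1$ is smooth, supported in $[\eps/2,2/\delta]$ and equal to $1$ on $[\eps,1/\delta]$. On the \emph{inner zone} $[\eps/2,\eps]$ we take $\chi_0$ non-decreasing and independent of $\delta$. On the \emph{outer zone} $[1/\delta,2/\delta]$ we require $|\chi_0^{(k)}|\le C\delta^k$ for $k\le3$. Define
\[
\ell(t)=\frac1{\sqrt t}\int\chi\log\Big(1+\frac m\delta\Big),\qquad
p(t)=\sqrt t\int\chi gj,\qquad Y(t)=1+t\,e_{\eps\sqrt t/2}(t).
\]
By Lemma~\ref{energy.lem},
\begin{equation}\label{Y}
\int_t^{2t}Y(s)\frac{\mathrm ds}s\le C.
\end{equation}
We have $\log(1+m/\delta)\ge-C\delta$ on the support of $\chi(t,\cdot)$, whose length is at most $2\sqrt t/\delta$. Using~\eqref{min} on $[\eps\sqrt t,2\eps\sqrt t]$, we get
\begin{equation}\label{lower}
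\ell(t)\ge\eps\log\frac{\eta}{2\delta}-C.
\end{equation}

\medskip
\noindent{\em Step 2: Estimates uniform in $\delta$.}
By~\eqref{young} and~\eqref{sup}, in the region $r\ge\eps\sqrt t/2$ we have
\[
\rho\le C\sqrt{Y/t},\quad \int|w_r|^2\le CY/t,\quad |U|\le C\sqrt Y/t,\quad\int U^2\le CYt^{-3/2}.
\]
We claim that, when $r/\sqrt t$ is restricted to either of the two zones,
\begin{equation}\label{zones}
\kappa\le C\sqrt{Y/t},\quad\int\kappa\le C,\quad\int g|j|\le C\sqrt{Y/t},\quad g|\chi_r|\le C/\sqrt t.
\end{equation}
In the inner zone this is clear, since $g\le2/\eta$ by~\eqref{min}. In the outer zone,~\eqref{mout} gives $g\le2/\delta$ and $\int\rho\le C\delta^2$. Hence $\int(|j|+|\rho_r|)\le C\delta\sqrt{Y/t}$ there. Comparing $\rho$ with its mean over the zone, we deduce that $\rho\le C\delta\sqrt{Y/t}$. As $|\chi_r|\le C\delta/\sqrt t$ there, the claim follows.

The derivatives of $\chi$ are supported in the two zones, and satisfy $|\chi_t|\le C/t$ and $|\partial_r^k\chi|\le Ct^{-k/2}$. Thus~\eqref{zones} gives $|\mathcal R|\le CYt^{-3/2}$, and~\eqref{log2} yields
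\begin{equation}\label{p}
tp'\ge p/2-CY.
\end{equation}
Consider now the last term of~\eqref{log1}. The contribution of the inner zone is non-positive, because $\chi_t\le0$ and $m>0$ there. The outer zone contributes at most $Ct^{-1}\cdot\delta\cdot\sqrt t/\delta$. Therefore
\begin{equation}\label{l}
t\ell'\le-\ell/2+p+C.
\end{equation}

\medskip
\noindent{\em Step 3: Conclusion.}
Combining~\eqref{p} and~\eqref{l}, we obtain
\[
\ell\le CY+t(4p-2\ell)'.
\]
Clearly $|\ell|+|p|\le C_\delta Y$. By~\eqref{Y}, there are $t'\in[t_1,2t_1]$ and $t''\in[t_2/2,t_2]$ at which $Y\le C$. We integrate against $\mathrm dt/t$ over $[t',t'']$. Since $t''\ge2t'$, estimates~\eqref{Y} and~\eqref{lower} give
\[
\Big(\eps\log\frac\eta{2\delta}-C\Big)\log\frac{t''}{t'}\le C_\delta.
\]
We fix $\delta$ so small that the first factor is at least $1$. Then $t_2/t_1\le4e^{C_\delta}$, as required.
\end{proof}

\section{Proof of Theorem~\ref{main.thm}}\label{proof1.sec}

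We first show that $b(t)\to0$, by propagating smallness from the times given by Proposition~\ref{window.prop}. Let $K\ge2$ and $0<s\le t$. Integrating~\eqref{mono} over $[s,t]$ with $R=K\sqrt t$, and using~\eqref{bV} and~\eqref{h}, we find
\begin{equation}\label{prop}
b(t)\le\frac{V_{K\sqrt t}(s)}s+C\big(t+q(t)+K^{-4}\big).
\end{equation}
Fix $\eta\in(0,1/16)$, and set $K=\eta^{-1/4}$ and $L=1/\eta$. Let $\Lambda$ be given by Proposition~\ref{window.prop} for the value $\eta(K^2L)^{-2}$. Below, $t$ is small depending on $\eta$, while $C$ does not depend on $\eta$.

\medskip
\noindent{\em Step 1: Smallness on an interval.}
Choose $s\in[t/(L\Lambda),t/L]$ with $b(s)\le\eta(K^2L)^{-2}$. Since $\phi_R\le C\min\{|x|^2,R^4|x|^{-2}\}$, we have
\[
V_R(s)/s\le C(R^2/s)^2b(s)\quad\text{for }R\ge\sqrt s.
\]
Applying~\eqref{prop} between $s$ and any $\tau\in[s,Ls]$, we deduce that
\begin{equation}\label{small}
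b\le C\eta\quad\text{on }[s,Ls].
\end{equation}

\medskip
\noindent{\em Step 2: Smallness at time $t$.}
Let $t_0=Ls/3$. If $\tau=2^{-k}t_0\ge2s$ with $k\ge1$, then $[\tau/2,3\tau]\subset[s,Ls]$. We use Lemma~\ref{energy.lem} and~\eqref{small} on the corresponding intervals $[\tau,2\tau]$, and~\eqref{I} on the rest of $(0,t_0]$. This gives
\[
I(t_0)\le I(4s)+C\sum_{k\ge1}(2^{-k}t_0\eta)^{1/2}\le C\sqrt{\eta t_0}.
\]
Let $R=K\sqrt t$, so that $R^2/t_0\le3K^2\Lambda$. By~\eqref{prop}, applied between $t_0$ and $t$, and by~\eqref{V},
\[
b(t)\le C\eta+CK^2\Lambda\int_{|x|<20K\sqrt t}|u^*|^2.
\]
Hence $\limsup_{t\downarrow0}b(t)\le C\eta$. As $\eta$ is arbitrary,
\begin{equation}\label{B0}
\lim_{t\downarrow0}B(t)=0.
\end{equation}

\medskip
\noindent{\em Step 3: Conclusion.}
Fix $\eps>0$, $K\ge2$ and $R'>0$. By~\eqref{ann}, for small $t$,
\[
\int_{\eps\sqrt t<|x|<R'}|u(t)|^2\le C_{\eps,K}\,b(t)+CK^{-2}+2\int_{|x|<2R'}|u^*|^2.
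\]
Moreover $u(t)\to u^*$ in $L^2(|x|>R')$. Letting $t\downarrow0$, and then $K\to\infty$ and $R'\downarrow0$, we obtain the first limit in the theorem. The second follows from the conservation of mass.\hfill$\Box$

\section{Proof of Theorem~\ref{rate.thm}}\label{proof2.sec}

We integrate~\eqref{mono} from the blow-up time, along a radius which tends to zero more slowly than $\sqrt t$. The error caused by the motion of the radius involves the kinetic energy in an annulus only. We absorb it by Widman's hole-filling device~\cite{w}.

Fix $t_1\le1/3$ and $t_0\in(0,t_1/2)$, and set
\[
\beta=B(t_1),\qquad\omega(R,t)=\frac{R^{2+2\sigma}}{t^2}+\frac{\beta t}{R^4}.
\]
Constants may now depend on $\sigma$, but not on $t_0$ or $t_1$. The hypothesis on $u^*$ gives $q(t)\le Ct^\sigma$ and $\int_{|x|<20R}|x|^2|u^*|^2\le CR^{2+2\sigma}$. By~\eqref{h},
\begin{equation}\label{omega}
1+\sup_{0<s\le t}h_{R/2}(s)\le C\omega(R,t)\quad\text{for }t\le t_1,\ R\ge4\sqrt t.
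\end{equation}

\medskip
\noindent{\em Step 1: Dependence on the radius.}
Let $t\le t_1$ and $R\ge4\sqrt t$. Take $\xi\in C_0^\infty(3/4,15)$ with $\xi=1$ on $[1,10]$, and put
\[
W_R(t)=\intrn R^2\xi(|x|/R)^2|u(t)|^2\diff x,\qquad d_R=e_{R/2}-e_{20R}.
\]
The function $R\,\partial_R\phi_R$ is $O(R^2)$ and is supported in $R\le r\le10R$. Hence $R\,\partial_RV_R\le CW_R$. By Cauchy--Schwarz, $|W_R'|\le C(W_Rd_R)^{1/2}$. Next we use~\eqref{virial}, and~\eqref{gn} with $a$ equal to $1$ on $[3R/4,15R]$ and supported in $[R/2,20R]$. This gives $|W_R''|\le C(d_R+h_{R/2})$. In particular $sW_R''(s)$ is integrable near $0$ and, as in the proof of Lemma~\ref{virial.lem},
\[
W_R(t)=W_R(0^+)+tW_R'(t)-\int_0^tsW_R''(s)\diff s.
\]
Since $W_R(0^+)\le CR^{2+2\sigma}$, Young's inequality and~\eqref{omega} yield
\begin{equation}\label{dR}
\frac{R\,\partial_RV_R(t)}{t^2}\le C\Big(\omega(R,t)+d_R(t)+\frac1{t^2}\int_0^ts\,d_R(s)\diff s\Big).
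\end{equation}

\medskip
\noindent{\em Step 2: Integration along a moving radius.}
For a positive function $\lambda$ on $[t_0,t_1]$, let
\[
G[\lambda]=\int_{t_0}^{t_1}\frac{D(\lambda(t),t)}{t^2}\diff t.
\]
This quantity is non-increasing in $\lambda$. Call $\lambda$ \emph{admissible} if it is Lipschitz, satisfies $\lambda(t)\ge\sqrt t$ and $0\le\lambda'\le\lambda/t$, and is constant on $[t_1/2,t_1]$. We claim that then
\begin{equation}\label{hole}
\frac{V_{4\lambda(t_1)}(t_1)}{t_1}+G[80\lambda]
\le\frac{V_{4\lambda(t_0)}(t_0)}{t_0}+C_0\big(G[\lambda]-G[80\lambda]\big)+C\int_{t_0}^{t_1}\omega(\lambda(t),t)\diff t.
\end{equation}
Indeed, let $R(t)=4\lambda(t)$. By~\eqref{mono},~\eqref{omega} and~\eqref{dR},
\begin{multline*}
\frac{\mathrm d}{\mathrm dt}\frac{V_{R(t)}(t)}t+\frac{D(80\lambda,t)}{t^2}\\
\le C\omega(\lambda,t)+C\,\frac{D(\lambda,t)-D(80\lambda,t)}{t^2}+C\mathbf 1_{t<t_1/2}\,d_{R(t)}(t).
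\end{multline*}
For $s\le t\le2s$ we have $\lambda(s)\le\lambda(t)\le2\lambda(s)$, and so $d_{R(s)}(s)\le e_{\lambda(t)}(s)-e_{80\lambda(t)}(s)$. As $\int_s^{2s}st^{-2}\diff t=1/2$, Fubini's theorem gives
\[
\int_{t_0}^{t_1/2}d_{R(s)}(s)\diff s\le2\big(G[\lambda]-G[80\lambda]\big).
\]
This proves~\eqref{hole}.

\medskip
\noindent{\em Step 3: Iteration.}
Fix $\alpha$ with $\frac1{2+2\sigma}<\alpha<\frac12$, and let $K\ge1$. Writing $\hat t=\min\{2t,t_1\}$, we define, for $n\ge0$,
\[
\lambda_n(t)=\max\big\{80^{-n}K\,t_1^{1/2-\alpha}\,\hat t^{\,\alpha},\ \hat t^{\,1/2}\big\},
\qquad\Omega_n=\int_0^{t_1}\omega(\lambda_n(t),t)\diff t.
\]
The functions $\lambda_n$ are admissible. Since $\lambda_n\le\lambda_0$ and $\alpha(2+2\sigma)>1$,
\begin{align}
\Omega_n&\le CK^4t_1^\sigma+\beta\int_0^{t_1}\min\Big\{1,\Big(\frac{80^n}K\Big)^4\Big(\frac t{t_1}\Big)^{2-4\alpha}\Big\}\frac{\mathrm dt}t\notag\\
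&\le CK^4t_1^\sigma+C\beta\log(1+80^n/K).\label{Omega}
\end{align}
By~\eqref{V},~\eqref{I} and~\eqref{B0}, with $t_1$ and $K$ fixed,
\begin{equation}\label{Z}
Z:=\sup_n\frac{V_{4\lambda_n(t_0)}(t_0)}{t_0}\le C\Big(B(t_0)+\frac{\lambda_0(t_0)^{2+2\sigma}}{t_0}\Big)\to0\quad\text{as }t_0\downarrow0.
\end{equation}

We have $80\lambda_{n+1}(t)=\lambda_n(t)$ unless $\lambda_n(t)<80\,\hat t^{\,1/2}$. In the latter case,~\eqref{I} gives $t^{-2}D(\lambda_n,t)\le C\beta/t\le C\omega(\lambda_n,t)$. Hence $G[\lambda_n]\le G[80\lambda_{n+1}]+C\Omega_n$. Applying~\eqref{hole} to $\lambda_{n+1}$, we obtain
\[
G[\lambda_n]\le\theta\,G[\lambda_{n+1}]+C(Z+\Omega_n+\Omega_{n+1}),\qquad\theta=\frac{C_0}{1+C_0}<1.
\]
The sequence $G[\lambda_n]$ is bounded by $C\beta\log(t_1/t_0)$, again by~\eqref{I}. We may therefore iterate, and~\eqref{Omega} gives
\[
G[\lambda_0]+\Omega_0\le C\big(Z+K^4t_1^\sigma+\gamma(K)\beta\big),\qquad\gamma(K)=\sum_{n\ge0}\theta^n\log(1+80^n/K).
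\]
Note that $\gamma(K)\to0$ as $K\to\infty$. We insert this bound into~\eqref{hole} with $\lambda=\lambda_0$, and let $t_0\downarrow0$ using~\eqref{Z}. In view of~\eqref{bV} and~\eqref{h}, the result is
\[
b(t_1)\le CK^4t_1^\sigma+C\big(\gamma(K)+K^{-4}\big)B(t_1),
\]
with $C$ independent of $K$ and $t_1$.

\medskip
\noindent{\em Step 4: Conclusion.}
Fixing $K$ large enough, we get $B(t)\le Ct^\sigma+\frac16B(3t)$ for $t\le1/9$. Since $3^\sigma/6\le1/2$ and $B$ is bounded, iteration gives
\begin{equation}\label{Bsigma}
B(t)\le Ct^\sigma.
\end{equation}
This contains the first estimate of the theorem.

It also shows that the region $Lt^{(1+\sigma)/2}<|x|<\sqrt t$ carries mass at most $CL^{-2}$. By Theorem~\ref{main.thm}, if $L$ is large and $t$ is small, the ball of radius $Lt^{(1+\sigma)/2}$ then carries mass at least $m_0/2>0$. On the other hand, the H\"older and Gagliardo--Nirenberg inequalities give
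\begin{equation}\label{ball}
\int_{|x|<R}|u|^2\le CR^{\frac{2N}{N+2}}\|u\|_{L^{2+4/N}}^2\le C\big(R\nld{\nabla u}\big)^{\frac{2N}{N+2}}.
\end{equation}
The lower bound on $\nld{\nabla u(t)}$ follows.\hfill$\Box$

\section{Proofs of Theorem~\ref{total.thm} and Corollary~\ref{main.cor}}\label{proof3.sec}

\begin{proof}[Proof of Theorem~\ref{total.thm}]
Assume (i), and keep the reversed time variable for the moment. Estimate~\eqref{Bsigma} holds with $\sigma=1$, and so $I(t)\le Ct$. We apply~\eqref{lip} with $\chi=\min\{(|x|-\sqrt t)_+,L\}$ and let $L\to\infty$. This gives
\[
\intrn|x|^2|u(t)|^2\diff x\le C\big(tb(t)+I(t)^2\big)\le Ct^2.
\]
We now return to the original time variable. The solution belongs to $\Sigma$ near $T$, hence on $[0,T)$, and $\Gamma(t)=O((T-t)^2)$. By~\eqref{glassey} this forces $\Gamma(t)=8E(T-t)^2$. Since $u\ne0$, we have $E>0$, which proves (ii).

If (ii) holds, define $v$ by~\eqref{pc}. The variance of $v$ at time $1/(T-t)$ equals $\Gamma(t)/(T-t)^2$, which is constant. By~\eqref{glassey} applied to $v$, the energy of $v$ is zero. This is (iii). Finally, (iii) implies that $\Gamma(t)\to0$ as $t\uparrow T$, whence (i).
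\end{proof}

\begin{proof}[Proof of Corollary~\ref{main.cor}]
(a) We know that $T\le T_0$. If $T=T_0$, then $\Gamma(t)\to0$ and so $u^*=0$. By Theorem~\ref{total.thm}, $T_0$ is then a double zero, contrary to the assumption.

(b) By time reversal, it is enough to prove forward blow-up. If $\Gamma'(0)<0$, it follows from~\eqref{glassey}. Suppose that $\Gamma'(0)>0$ and that $u$ is global in forward time. Let $\tilde u$ be the transform~\eqref{pc} of $u|_{[1,\infty)}$, with $T=1$. It is a radial solution in $\Sigma$ on $[0,1)$, with variance
\[
\Gamma(0)(1-t)^2+\Gamma'(0)(1-t).
\]
This polynomial has its first positive zero at $t=1$, and the zero is simple. This contradicts (a).

(c) Define $\tilde u$ as in (b). Either $\tilde u$ extends continuously to $t=1$, or Theorem~\ref{main.thm} applies to it. In both cases there is $f\in L^2$ such that $\|\tilde u(t)-f\|_{L^2(|x|>\eps\sqrt{1-t})}\to0$ as $t\uparrow1$, for every $\eps>0$. Inverting~\eqref{pc}, we find
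\[
\big\|u(t)-t^{-N/2}e^{i|x|^2/4t}f(x/t)\big\|_{L^2(|x|>\eps\sqrt t)}\to0\quad\text{as }t\to\infty.
\]
Define $u_+\in L^2$ by $(4\pi i)^{-N/2}\int e^{-iz\cdot y/2}u_+(y)\diff y=f(z)$. The explicit formula for $e^{it\Delta}$ shows that $e^{it\Delta}u_+-t^{-N/2}e^{i|x|^2/4t}f(x/t)\to0$ in $L^2$, and (c) follows.
\end{proof}

\end{document}
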